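# The $C^1$ connecting lemma for pseudo-orbits holds for every diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonatti and Crovisier proved that two points joined by pseudo-orbits with arbitrarily small jumps can be joined by a true orbit after a $C^1$-small perturbation, under a hypothesis on all the periodic orbits. We remove this hypothesis, in every dimension. We deduce a uniform connecting lemma for pseudo-orbits with a fixed jump size. For $C^{1+\alpha}$ diffeomorphisms we also deduce a connecting lemma in a fixed topology finer than $C^1$.

## 1. Introduction

Let $M$ be a closed manifold and $f\in\mathrm{Diff}^1(M)$. An *$\varepsilon$-pseudo-orbit* is a sequence $z_0,\dots,z_n$, $n\ge1$, with $d(z_i,f(z_{i-1}))\le\varepsilon$ for all $i$. For a compact set $K$, write $x\dashv_K y$ if for every $\varepsilon>0$ there is an $\varepsilon$-pseudo-orbit in $K$ from $x$ to $y$. Write $x\dashv y$ when $K=M$.

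### Known results

* Pugh [P] showed that a non-wandering point can be made periodic by a $C^1$-small perturbation.
* Hayashi's lemma [H, WX, A] connects a forward orbit and a backward orbit that accumulate on a common *non-periodic* point.
* Bonatti and Crovisier [BC, Théorème 1.2] proved that if $x\dashv y$, then $g^n(x)=y$ for some $n\ge1$ and some $g$ arbitrarily $C^1$-close to $f$. They assume that *every periodic orbit of $f$ is hyperbolic*. On surfaces they also allow irrational elliptic orbits.
* Arnaud, Bonatti and Crovisier [ABC] weakened hyperbolicity to a *non-resonance* condition, recalled in [AC, §3]. It requires in particular that eigenvalues of modulus one be simple and not be roots of unity. Crovisier [C1] gave a localized version. To my knowledge these are the best general results.
* Shi and Wang [SW] proved a $C^r$ version for dynamically coherent partially hyperbolic maps that preserve an orientation of a one-dimensional centre bundle.

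Crovisier [C2, §I.2] states the lemma for area-preserving surface maps with finitely many periodic points of each period. He remarks that this assumption is "probably not essential", and that non-periodicity in Hayashi's lemma is "maybe not essential".

The theorem of [BC] is sometimes quoted without its hypothesis, for instance in [SW]. However, its statement contains the hypothesis and its proof uses it. One cannot remove it by first making $f$ Kupka–Smale, because that perturbation can destroy the relation $x\dashv y$. For example, all pairs of points are related for the identity of a connected manifold, but not for nearby Morse–Smale maps.

### New results

**Theorem A.** *Let $f$ be any $C^1$ diffeomorphism of $M$. Let $K$ be compact, $U\supset K$ open, and $x\dashv_K y$. Every $C^1$-neighbourhood of the identity contains a $C^\infty$ diffeomorphism $h$, supported in $U$, such that $g=h\circ f$ satisfies $g^n(x)=y$ for some $n\ge1$, with $x,g(x),\dots,g^n(x)\in U$.*

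Resonances, Jordan blocks and non-isolated periodic points are all allowed. Since the converse is obvious, $x\dashv y$ holds *if and only if* arbitrarily $C^1$-small perturbations connect $x$ to $y$.

With no hypothesis left, compactness arguments become available. They give the next two statements.

**Corollary B.** *Let $\mathcal K\subset\mathrm{Diff}^1(M)$ be compact and let $\mathcal V$ be a $C^1$-neighbourhood of the identity. There are $\varepsilon>0$, an integer $n_0$, and a $C^\infty$-compact set $\mathcal H\subset\mathcal V$ with the following property. If $f\in\mathcal K$ has an $\varepsilon$-pseudo-orbit from $x$ to $y$, then $(h\circ f)^n(x)=y$ for some $h\in\mathcal H$ and $1\le n\le n_0$.*

For a modulus of continuity $\omega$, the $C^{1,\omega}$ norm of $u$ is its $C^1$ norm plus $\sup\|Du(z)-Du(z')\|/\omega(|z-z'|)$. We compute it in a fixed finite atlas, with the target $M$ embedded in a Euclidean space.

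**Corollary C.** *There is a concave modulus of continuity $\omega$, depending only on $M$, with the following property. If $f$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$ and $x\dashv y$, then there are diffeomorphisms $g$, with $\|g-f\|_{C^{1,\omega}}$ arbitrarily small, such that $g^n(x)=y$ for some $n\ge1$.*

The modulus $\omega$ is not explicit, and no claim is made about Hölder topologies.

Let $\mathcal R(f)=\{x:x\dashv x\}$. One says that $f$ has *no $C^r$ $\Omega$-explosion* if each neighbourhood of the non-wandering set $\Omega(f)$ contains $\Omega(g)$ for all $g$ sufficiently $C^r$-close to $f$.

**Corollary D.** *For every $f\in\mathrm{Diff}^1(M)$:*

1. *Every point of $\mathcal R(f)$ can be made periodic by a $C^1$-small perturbation.*
2. *The map $f$ has no $C^1$ $\Omega$-explosion if and only if it has no $C^0$ $\Omega$-explosion, if and only if $\Omega(f)=\mathcal R(f)$.*
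3. *If the forward orbit of $x$ and the backward orbit of $y$ accumulate on a common point, periodic or not, then a $C^1$-small perturbation connects $x$ to $y$.*

Our perturbations need not preserve volume. For conservative maps of a connected manifold, with $K=M$, the difficulty addressed here does not arise: all pairs of points are related, so one may first perturb to a generic map.

### Method

The new step is Proposition 1. We minimize an action over pseudo-orbits of all lengths. We show that, near periodic points of bounded period, the jumps of a minimizer depend on position with a *small* Lipschitz constant. A single $C^1$-small perturbation then absorbs all these jumps.

The action is modelled on Mañé's Lagrangian of a vector field [Mn], and the estimate is inspired by Mather's crossing lemma and graph theorem [Mt]. Hyperbolic directions would prevent the Lipschitz constant from being small. We neutralize them by allowing certain jumps free of charge.

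The remaining jumps are removed by Proposition 2, a version of the argument of [BC] that is uniform in the scale. We prove it in full.

Besides elementary tools, we use the Lovász local lemma and the persistence of normally contracting manifolds. Both are stated where they are used.

## 2. Reduction to two propositions

Call a $C^1$ diffeomorphism $f$ of $\mathbb R^d$ *uniform* if $Df$ and $Df^{-1}$ are bounded and $Df$ is uniformly continuous. Fix $\Lambda\ge2$ with $\|Df^{\pm1}\|\le\Lambda/2$. A sequence $(z_i)$ has a *$g$-jump at $i$* if $z_i\ne g(z_{i-1})$. The size of this jump is $|z_i-g(z_{i-1})|$.

**Proposition 1.** *Let $f$ be uniform, $K$ compact, and $W\supset K$ open and bounded. Suppose that $x\dashv_K y$ and that $y\neq f^n(x)$ for all $n\ge1$. Fix $Q\ge1$. For all large integers $\nu$ there are a diffeomorphism $g_\nu$, a number $\rho_\nu>0$, and a finite sequence $(z_i)$ in $W$ such that, as $\nu\to\infty$:*

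1. *$\rho_\nu\to0$, $\|g_\nu-f\|_{C^1}\to0$ and $\sup|g_\nu-f|=o(\rho_\nu)$.*
2. *The length of the sequence tends to infinity, and its endpoints tend to $x$ and $y$. If $x=y$, both endpoints equal $x$.*
3. *Its $g_\nu$-jumps have size $o(\rho_\nu)$, uniformly. There is no $g_\nu$-jump at $i$ if $|f^Q(z_i)-z_i|\le\rho_\nu$.*

**Proposition 2.** *Let $f$ be uniform and $0<\eta<1$. There are $Q_0\ge1$ and $\theta>0$ with the following property. Let $g$ be a diffeomorphism with $\|g-f\|_{C^1}\le\theta$, and let $0<\rho\le\theta$. Let $z_0,\dots,z_n$, with $n>Q_0$, be a sequence such that at every $g$-jump $i$,*
$$|z_i-g(z_{i-1})|\le\theta\rho\qquad\text{and}\qquad |g^m(z_i)-z_i|\ge\rho\quad(1\le m\le Q_0).$$
*Then there is a diffeomorphism $h$ with $\|h-\mathrm{id}\|_{C^1}\le\eta$ such that $g\circ h$ has an orbit segment of positive length from $z_0$ to $z_n$, contained in the $\eta$-neighbourhood of $\{z_0,\dots,z_n\}$.*

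### Proof of Theorem A

Suppose first that $y=f^n(x)$, with $n\ge1$ minimal. Sufficiently fine pseudo-orbits from $x$ to $y$ have length at least $n$ and follow this orbit segment. So the segment lies in $K$, and we take $h=\mathrm{id}$. From now on assume that $y\ne f^n(x)$ for all $n\geq1$.

*Extension to Euclidean space.* Embed $M$ in $\mathbb R^{d_0}$. Extend $f$ and $f^{-1}$ to compactly supported $C^1$ maps $f_1,f_2:\mathbb R^{d_0}\to\mathbb R^{d_0}$. With $d=2d_0$, the map
$$(z,z')\mapsto\big(z'+f_1(z),\;z-f_2(z'+f_1(z))\big)$$
is a uniform diffeomorphism of $\mathbb R^d$, being a composition of two shears and a swap. It equals $f$ on $M=M\times\{0\}$.

Let $\pi$ be the nearest-point projection onto $M$. Take a compactly supported smooth vector field equal to $\pi(z)-z$ near $M$, and compose the map above with its time-$t$ map. For large $t$ we get a uniform extension $\tilde f$ of $f$ whose induced map on the normal bundle has norm less than $\min(1,1/\sup\|Df^{-1}\|)$. Thus $M$ is normally contracting.

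By Hirsch–Pugh–Shub [HPS, Theorem 4.1], every $\tilde g$ that is $C^1$-close to $\tilde f$ has the following properties.

* It has an invariant $C^1$ manifold $M'$, which tends to $M$ in the $C^1$ sense as $\tilde g\to\tilde f$.
* The strong stable discs of the points of $M'$ fibre a neighbourhood of $M$ of uniform size, and are uniformly transverse to $M'$. The projection $\varpi$ onto $M'$ along these discs commutes with $\tilde g$ and satisfies $|\varpi(z)-z|\le C\operatorname{dist}(z,M')$.

*Connection in Euclidean space.* Given $\eta$, take $Q_0$ and $\theta$ from Proposition 2 for $\tilde f$. Apply Proposition 1 with $Q=Q_0!$ and with $W$ the $\eta$-neighbourhood of $K$.

For large $\nu$, every jump $i$ satisfies $|g_\nu^Q(z_i)-z_i|\ge\rho_\nu/2$. If $m$ divides $Q$, then $|g_\nu^Q(z)-z|\le Q\Lambda^Q|g_\nu^m(z)-z|$. So for large $\nu$, Proposition 2 applies with $\rho=\rho_\nu/(2Q\Lambda^Q)$.

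Letting $\eta\to0$, we obtain diffeomorphisms $\tilde g_k\to\tilde f$ in $C^1$, with orbit segments of positive length lying within $o(1)$ of $K$. Their endpoints tend to $x$ and $y$, and coincide if $x=y$.

*Return to $M$.* Let $M_k$ and $\varpi_k$ be associated with $\tilde g_k$. Put $g_k=\pi\circ\tilde g_k\circ(\pi|_{M_k})^{-1}$. Then $g_k\to f$ in $\mathrm{Diff}^1(M)$. The map $\pi\circ\varpi_k$ sends our segment to an orbit segment of $g_k$, moving its points by $o(1)$. After conjugating by diffeomorphisms that tend to the identity, the endpoints are exactly $x$ and $y$.

Write $g_k\circ f^{-1}(z)=\exp_z X_k(z)$, where $X_k\to0$ in $C^1$. Multiply $X_k$ by a fixed cut-off function supported in $U$ and equal to $1$ near $K$. Then smooth it, keeping its values at the finitely many points of the segment. For large $k$ this defines the required $h$. ∎

## 3. Proof of Proposition 1

Put
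$$F=f^Q,\qquad w(z)=F(z)-z,\qquad v=|w|,\qquad q=2d+2.$$
The function $v$ is Lipschitz, and $v\circ f^{\pm1}\le\Lambda v$. Fix a smooth function $\psi:\mathbb R^d\to[0,1]$ equal to $0$ on $K$ and to $1$ outside $W$. Constants denoted $C$ do not depend on $\nu$.

### 3.1. Free jumps

Given $\nu\ge3$, put $\sigma=1-2/\nu$ and $\bar\sigma=1-1/\nu$. We will choose, in this order and depending on $\nu$, a small $\kappa>0$, a large $R\ge\nu$, a large integer $L$, and a small $\varepsilon>0$. Put
$$\rho=\varepsilon^{1/4},\qquad J=\lceil\varepsilon^{-1/8}\rceil,\qquad\tau(z)=\varepsilon^{1-\psi(z)}.$$
We take $\varepsilon$ small enough that
$$JR\rho\log(1/\varepsilon)\le1/\nu.\tag{1}$$

Let $E^\pm(b)$ be the sum of the real generalized eigenspaces of $DF(b)^{\pm1}$ for the eigenvalues of modulus at most $\sigma$. Define the closed sets
$$P^\pm=\Big\{z:\ \min_{0\le t\le L}\bar\sigma^{\,t}\,v(F^{\mp t}z)\le\kappa\rho\Big\}.$$
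Put
$$S^\pm(b)=\begin{cases}b+\{e\in E^\pm(b):|e|\le\rho/\nu\}&\text{if }b\in P^\pm\text{ and }v(b)\ge R\rho,\\ \{b\}&\text{otherwise.}\end{cases}$$
The relation $e\in E^\pm(b)$ is closed, by continuity of the spectral projection for a circle of radius slightly larger than $\sigma$. Hence the relations $z\in S^\pm(b)$ are closed.

Jumps within these discs will cost nothing. The next lemma says that a pseudo-orbit coming from $\{v\le\rho\}$ cannot arrive on the boundary of such a disc.

**Lemma 3.** *The parameters can be chosen so that the following holds for both signs. Let $v(b)\ge R\rho$ and $z\in S^\pm(b)$. Suppose there is a $\Lambda\varepsilon^{1/2}$-pseudo-orbit $y_0,\dots,y_k=z$ of $f^{\pm1}$ with $v(y_0)\le\rho$ and $v(y_l)<R\rho$ for $l<k$. Then $z+e\in S^\pm(b)$ for all sufficiently small $e\in E^\pm(b)$.*

*Proof.* In this proof, $O(\cdot)$ and $o(\cdot)$ refer to $\varepsilon\to0$ with $\nu,\kappa,R,L$ fixed. They are uniform in the points involved.

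*Choice of $\kappa$.* Let $A=DF(b)^{\pm1}$. Some circle centred at $0$, with radius in $(\sigma,\bar\sigma)$, is at distance at least $1/(2(d+1)\nu)$ from the spectrum of $A$. Let $\Pi$ be the spectral projection for its interior. Cramer's rule bounds the resolvent on this circle. The Cauchy integral then gives
$$\|A^t\Pi\|\le C_\nu\bar\sigma^{\,t}\qquad(t\ge0),$$
where $C_\nu$ depends only on $\nu,d,\Lambda,Q$. In particular, on the range of $\Pi$ the inverse of $A-I$ has norm at most $\nu C_\nu$.

Suppose that both $z$ and $b$ belong to $P^\pm$. All their iterates under $F^t$, $|t|\le L+1$, are then within $O(\rho)$ of $b$. So for $z'\in\{z,b\}$ and $0\le t\le L$,
$$w(z')=A^t\,w(F^{\mp t}z')+o(\rho).$$
The definition of $P^\pm$ gives $|\Pi w(z')|\le C_\nu\kappa\rho+o(\rho)$. Moreover, $z-b$ lies in the range of $\Pi$, and
$$(DF(b)-I)(z-b)=w(z)-w(b)+o(\rho).$$
Apply $\Pi$, and for the minus sign also multiply by $-A$. This gives $|z-b|\le C'_\nu\kappa\rho+o(\rho)$, with $C_\nu'$ independent of $\kappa,R,L$. Choose $\kappa<1/(2\nu C'_\nu)$. Then $|z-b|<\rho/\nu$ for small $\varepsilon$, and the conclusion follows.

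It remains to show that $z\in P^\pm$. This also forces $b\in P^\pm$, since otherwise $z=b$.

*Choice of $R$ and $L$.* Let $t=\min(L,\lfloor k/Q\rfloor)$. Then $F^{\mp t}z=y_{k-tQ}+o(\rho)$.

If $t<L$, then $v(y_l)\le2\Lambda^l\rho$ for all $l\le k$. Thus
$$v(F^{\mp t}z)\le2\Lambda^Q\rho\qquad\text{and}\qquad R\rho\le v(b)\le(2\Lambda^k+C)\rho.$$
Choose $R$ so large that the second inequality forces $2\Lambda^Q\bar\sigma^{\lfloor k/Q\rfloor}\le\kappa$. Then $z\in P^\pm$.

If $t=L$, then $v(F^{\mp L}z)\le2R\rho$. Choose $L$ with $2R\bar\sigma^L\le\kappa$. Again $z\in P^\pm$. ∎

From now on, limits refer to $\nu\to\infty$.

### 3.2. The minimizing chain

A *chain* is a sequence of triples $(b_i^+,b_i,b_i^-)_{0\le i\le n}$, of any length $n\ge1$, with
$$b_0=x,\qquad b_n=y,\qquad b_i^\pm\in S^\pm(b_i).$$
A constant triple $(z,z,z)$ is always allowed. The *paid jumps* and the *action* of the chain are
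$$u_i=b_i^+-f(b_{i-1}^-),\qquad \mathcal A=\sum_{i=1}^n\big(\tau(b_i)^q+|u_i|^q\big).$$

Take an $\varepsilon$-pseudo-orbit in $K$ from $x$ to $y$. Round its intermediate points to an $\varepsilon$-net of $K$ with at most $C\varepsilon^{-d}$ points, and erase loops. This gives a chain of action at most $C\varepsilon^{q-d}$, which is at most $\varepsilon^{q/2}$ for small $\varepsilon$.

Chains of action at most $\varepsilon^{q/2}$ have bounded length, since $\tau\ge\varepsilon$. They also satisfy $\psi(b_i)\le1/2$, so $b_i\in W$. By compactness there is a chain of minimal action. Fix one. It satisfies
$$|u_i|\le\varepsilon^{1/2},\qquad |b_i-f(b_{i-1})|\le C\rho/\nu.\tag{2}$$

Call an index $i$ *near* if $v(b_i)\le\rho$, and *far* if $v(b_i)\ge R\rho$. The triple is constant at every index that is not far. A near index is *regular* if, on each side of it, there is a far index or there are at least $J$ indices.

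For a regular index $i$, let $i^+$ be the first index after $i$ that is far or equals $i+J$. Let $i^-$ be the last index before $i$ that is far or equals $i-J$. Since $v(b_{l\pm1})\le\Lambda v(b_l)+C\rho$ and $R,J\to\infty$, we have $|i^\pm-i|\to\infty$ uniformly.

Within $[i^-,i^+]$ we have $|b_{l+Q}-b_l|\le CR\rho$. Also $|\nabla\log\tau|\le C\log(1/\varepsilon)$. By (1), uniformly for $l,l'\in[i^-,i^+]$ with $l\equiv l'\pmod Q$,
$$|b_l-b_{l'}|\to0,\qquad \tau(b_l)/\tau(b_{l'})\to1.\tag{3}$$

Put $p_l=|u_l|^{q-2}u_l$. Varying the constant triple at an index $l$ with $i^-<l<i^+$ gives the Euler–Lagrange equation
$$p_l=Df(b_l)^{\mathsf T}p_{l+1}-\tau(b_l)^q\,\nabla\log\tau(b_l).\tag{4}$$

### 3.3. The Lipschitz estimate

**Lemma 4.** *For every $\eta>0$ and all large $\nu$, any two regular indices $i,j$ satisfy $|u_i-u_j|\le\eta|b_i-b_j|$.*

*Proof.* Suppose that, along a subsequence, there are regular indices $i<j$ with
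$$|u_i-u_j|>\eta|b_i-b_j|.$$
We pass to further subsequences freely, and constants may depend on $\eta$. Put $m=j-i$ and $s=\max(|u_i|,|u_j|)$. Then $0<s\le\varepsilon^{1/2}$ and $|b_j-b_i|\le2s/\eta$.

**Step 1: rescaling.** Compare the minimizer with the chain obtained by deleting the triples $i,\dots,j-1$. This gives
$$\sum_{l=i}^{j-1}\tau(b_l)^q+\sum_{l=i}^{j}|u_l|^q\le|u_i+b_j-b_i|^q\le Cs^q.\tag{5}$$
In particular $s\ge\varepsilon/C$.

For fixed $k$ we have $|b_{j+k}-b_{i+k}|=O(\varepsilon^{1/2})$, so $\tau(b_{j+k})/\tau(b_{i+k})\to1$. Together with (5), this bounds $\tau(b_{i+k})$ and $\tau(b_{j+k})$ by $Cs$ for $0\le k<Q$. (If $m<Q$, use the ratio estimate to reduce $k$ modulo $m$.) By (3), $\tau(b_l)\le Cs$ throughout $[i^-,i^+]$ and $[j^-,j^+]$. So on both intervals the last term of (4) is $o(s^{q-1})$, uniformly.

By (4), we may therefore assume that the following limits exist for all $k\in\mathbb Z$:
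$$A_k=\lim Df(b_{i+k})=\lim Df(b_{j+k}),\qquad D=\lim\frac{b_j-b_i}{s},$$
$$\hat u_k=\lim\frac{u_{i+k}}s,\qquad\hat u'_k=\lim\frac{u_{j+k}}s .$$
The sequence $(A_k)$ is $Q$-periodic by (3). Define $\Phi_0=I$ and $\Phi_{k+1}=A_k\Phi_k$ for $k\in\mathbb Z$. Put $\xi_k=|\hat u_k|^{q-2}\hat u_k$ and $\xi'_k=|\hat u'_k|^{q-2}\hat u'_k$. Equation (4) gives
$$\Phi_k^{\mathsf T}\xi_k=\xi_0,\qquad\Phi_k^{\mathsf T}\xi'_k=\xi'_0.$$

One of $\hat u_0,\hat u'_0$ has norm $1$, so one of $\hat u_1,\hat u'_0$ is nonzero. By (5),
$$|\hat u_0|^q+\max(|\hat u_1|,|\hat u_0'|)^q\le|\hat u_0+D|^q.$$
Hence $D\ne0$. Since $|\hat u_0-\hat u'_0|\ge\eta|D|$, we get
$$\xi_0\ne\xi'_0.\tag{6}$$

**Step 2: hyperbolic directions.** Write $\mathbb R^d=E^s\oplus E^c\oplus E^u$, according to the eigenvalues of $\Phi_Q$ of modulus $<1$, $=1$ and $>1$. We claim that
$$\xi_0\text{ and }\xi'_0\text{ are orthogonal to }E^s\oplus E^u.\tag{7}$$

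Put $G=(\Phi_Q^{\mathsf T})^{-1}$ and $\chi_t=p_{i+tQ}/s^{q-1}$. As long as the indices stay in $(i^-,i^+]$, equations (3) and (4) give, uniformly in $t$,
$$\chi_{t+1}=G\chi_t+o(1+|\chi_t|).$$
Decompose $\chi=\chi^1+\chi^2$ along the $G$-invariant splitting $(E^c\oplus E^u)^\perp\oplus(E^s)^\perp$. For suitable norms and constants $\lambda_1>\lambda>\lambda_2>1$,
$$\|G\chi^1\|\ge\lambda_1\|\chi^1\|,\qquad\|G\chi^2\|\le\lambda_2\|\chi^2\|.$$

Suppose that $\xi_0$ is not orthogonal to $E^s$. Then for some fixed $\gamma>0$ and all large $\nu$, the vector $\chi_0$ lies in
$$\Gamma=\{\chi:\|\chi^1\|\ge\gamma(1+\|\chi^2\|)\}.$$
On $\Gamma$ the error term is $o(\|\chi^1\|)$. By induction, $\chi_t\in\Gamma$ and $\|\chi^1_t\|\ge\gamma\lambda^t$ for every $t\ge0$ with $i+tQ\le i^+$. Take the last such $t$, and write $i^+=i+tQ+r$. We may assume that $r\in[0,Q)$ is constant.

If $i^+=i+J$, then $|p_{i+tQ}|\ge\varepsilon^{q-1}\lambda^{J/Q}/C\to\infty$, contradicting (2).

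Otherwise $i^+$ is far. Lemma 3 allows us to vary $b^+_{i^+}$ freely in the directions of $E^+(b_{i^+})$. Minimality gives
$$p_{i^+}\perp E^+(b_{i^+}).$$
Now $DF(b_{i^+})\to\Phi_r\Phi_Q\Phi_r^{-1}$ and $\sigma\to1$. So $E^+(b_{i^+})$ contains a subspace that converges to $\Phi_rE^s$. On the other hand, (4) gives
$$\Phi_r^{\mathsf T}p_{i^+}/s^{q-1}=\chi_t+o(|\chi_t|).$$
Hence $\chi_t^1=o(|\chi_t|)$, contradicting $\chi_t\in\Gamma$. Thus $\xi_0\perp E^s$.

To prove $\xi_0\perp E^u$, run the same argument backwards, with $G^{-1}$ and the splitting $(E^s\oplus E^c)^\perp\oplus(E^u)^\perp$. If $i^-$ is far, Lemma 3 with the minus sign allows us to vary $b^-_{i^-}$. This gives the required boundary condition
$$Df(b^-_{i^-})^{\mathsf T}p_{i^-+1}\perp E^-(b_{i^-}).$$
The same arguments apply at $j$. This proves (7).

**Step 3: $m$ is bounded.** Suppose that $m\to\infty$. Then (5) gives
$$\sum_{k\ge0}|\hat u_k|^q<\infty,\qquad\sum_{k\le0}|\hat u'_k|^q<\infty.$$
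So $G^t\xi_0\to0$ and $G^{-t}\xi'_0\to0$ as $t\to+\infty$. By (7), both vectors lie in a $G$-invariant space on which all eigenvalues have modulus one. Hence $\xi_0=\xi'_0=0$, contradicting (6).

We may thus assume that $m$ is constant. Then $A_{k+m}=A_k$ and $\xi'_k=\xi_{k+m}$. Put $B=\Phi_m$. Since $B^Q=\Phi_Q^m$, the matrix $B$ has the same stable, central and unstable spaces as $\Phi_Q$. Also
$$\langle\xi'_0,\cdot\rangle=\langle\xi_0,B^{-1}\cdot\rangle.$$

**Step 4: a shortcut inequality.** Put $\bar u_k=\hat u_k$ for $k\le0$ and $\bar u_k=\hat u'_k$ for $k\ge1$. We claim that every finitely supported sequence $(e_k)$ with $\sum_k\Phi_k^{-1}e_k=D$ satisfies
$$\sum_k\big(|\bar u_k+e_k|^q-|\bar u_k|^q\big)\ge0.\tag{8}$$

Define the finitely supported sequence
$$\zeta_k=\Phi_k\sum_{l\le k}\Phi_l^{-1}e_l\quad(k\le0),\qquad \zeta_k=-\Phi_k\sum_{l>k}\Phi_l^{-1}e_l\quad(k\ge1).$$
Delete the triples $i+1,\dots,j$. Translate the triple $i+k$ by $s\zeta_k$ for $k\le0$, and the triple $j+k$ by $s\zeta_k$ for $k\ge1$. For large $\nu$ only constant interior triples are moved, so the result is a chain.

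We have $\zeta_k-A_{k-1}\zeta_{k-1}=e_k$ for $k\ne1$, and $\zeta_1-A_0(\zeta_0-D)=e_1$. Hence the finitely many altered jumps equal $s(\bar u_k+e_k)+o(s)$. The retained terms $\tau^q$ change by $o(s^q)$, and the deleted terms of the action are nonnegative. Dividing the minimality inequality by $s^q$ and passing to the limit gives (8).

**Step 5: a profitable shortcut.** On $E^c$, write the real Jordan decomposition $B=\Theta\exp(\mathcal N)$. Here $\mathcal N$ is nilpotent, $\Theta$ and $\mathcal N$ are polynomials in $B$, and the powers $\Theta^t$, $t\in\mathbb Z$, are bounded.

By (6), (7) and Step 3, the form $\langle\xi_0,\cdot\rangle$ is nonzero on $E^c$. Let $a\ge0$ be the largest integer such that $\langle\xi_0,\mathcal N^a\cdot\rangle\neq0$ on $E^c$. By (7),
$$|\xi_{tm}|+|\xi'_{tm}|\le C(1+|t|)^a\qquad(t\in\mathbb Z).\tag{9}$$

Put $a'=\max(a-1,0)$. The form $\langle\xi_0-\xi'_0,\mathcal N^{a'}\cdot\rangle$ is nonzero on $E^c$. For $a=0$ this follows from (6) and (7). For $a\ge1$, its vanishing would mean that $\langle\xi_0,\mathcal N^{a-1}\cdot\rangle$ is $B$-invariant. A $B$-invariant form is annihilated by $\mathcal N$, because $\mathcal N$ is a nilpotent polynomial in $B$. This would contradict the definition of $a$. So we can choose $X\in E^c$ with
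$$\langle\xi_0-\xi'_0,\mathcal N^{a'}X\rangle=-1.$$

For large integers $T$ there are real numbers $c_t$, $1\le|t|\le T$, bounded independently of $T$, such that
$$\sum_{t<0}c_t\exp(-t\mathcal N)=T^{a'+1}\mathcal N^{a'}=-\sum_{t>0}c_t\exp(-t\mathcal N).\tag{10}$$
Indeed, on each side it suffices to prescribe the moments $T^{-1}\sum_t c_t(-t/T)^l=\pm\, l!\,\delta_{l,a'}$ for $0\le l<d$. Take $c_t$ to be a polynomial of degree less than $d$ in $-t/T$. The matrix of the resulting linear system converges to the Gram matrix of the monomials on an interval, which is invertible.

Put $Y=T^{a/(q-1)}$ and $\beta=\delta\,YT^{a'-a}$, where $0<\delta<1$. Thus $\beta\le Y$. Define
$$e_0=D,\qquad e_{tm}=\beta c_t\Theta^tX\quad(1\le|t|\le T),$$
and $e_k=0$ otherwise. Since $\Phi_{tm}^{-1}e_{tm}=\beta c_t\exp(-t\mathcal N)X$, equation (10) gives $\sum_k\Phi_k^{-1}e_k=D$.

We now use Taylor's inequality
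$$|u+e|^q-|u|^q\le q\langle|u|^{q-2}u,e\rangle+C\big(|u|^{q-2}|e|^2+|e|^q\big).$$
By (10), the linear terms with $k\ne0$ add up to $-q\beta T^{a'+1}$. By (9), $|\bar u_{tm}|\le CY$ for $|t|\le T$. So the sum in (8) is at most
$$C-q\beta T^{a'+1}+CTY^{q-2}\beta^2=C-(q-C\delta)\,\beta T^{a'+1},$$
with $C$ independent of $T$ and $\delta$.

Fix $\delta$ with $C\delta<q$. The quantity $\beta T^{a'+1}$ equals $\delta T$ if $a=0$, and $\delta T^{a-1+a/(q-1)}$ if $a\ge1$. In both cases it tends to infinity with $T$. This contradicts (8). ∎

### 3.4. End of the proof of Proposition 1

We first trim the ends of the chain. The estimate leading to (3) applies on any interval of length at most $3J$ without far indices.

Suppose that for infinitely many $\nu$ there is no far index and $n\le3J$. Then $F(x)=x$, and this estimate places $y$ on the periodic orbit of $x$, which is excluded. So for large $\nu$ we can define indices $k_0\le k_1$ as follows:

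* $k_0$ is the first index that is far or at least $J$;
* $k_1$ is the last index that is far or at most $n-J$.

Every near index in $[k_0,k_1]$ is regular.

If $F(x)\ne x$, then $k_0=0$ for large $\nu$, because $R\rho\to0$. If $F(x)=x$, the estimate just mentioned applies on $[0,k_0)$. The same reasoning applies at $y$. In all cases,
$$b_{k_0}=f^{k_0}(x)+o(1),\qquad b_{k_1}=f^{k_1-n}(y)+o(1),$$
and the points $f^{k_0}(x)$ and $f^{k_1-n}(y)$ range over a finite set. If $k_1-k_0$ were bounded along a subsequence, (2) would force $y=f^n(x)$ for large $\nu$ in that subsequence. Hence $k_1-k_0\to\infty$.

Round $k_0$ up to $i_0\equiv0\pmod Q$, and round $k_1$ down to $i_1\equiv n\pmod Q$. The required sequence is $b_{i_0},\dots,b_{i_1}$. Its endpoints tend to $x$ and $y$. If $x=y$, then $x$ is not periodic by hypothesis, so $i_0=0$ and $i_1=n$. This proves item 2.

By Lemma 4, the assignment $b_i\mapsto u_i$, for near indices $i\in[i_0,i_1]$, is well defined and has Lipschitz constant $o(1)$. Extend each coordinate to $\mathbb R^d$ with the same Lipschitz constant and the same bound. Mollify, and restore the finitely many prescribed values with small bump functions. We obtain a smooth map $\phi$ with
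$$\phi(b_i)=u_i,\qquad\sup|\phi|\le C\varepsilon^{1/2},\qquad\sup\|D\phi\|\to0.$$

Put $g_\nu=(\mathrm{id}-\phi)^{-1}\circ f$ and $\rho_\nu=\rho$. Item 1 holds, and all $g_\nu$-jumps are $o(\rho)$ by (2). If $i\in(i_0,i_1]$ is near, then $i-1$ is not far. Hence $b_i-\phi(b_i)=f(b_{i-1})$, that is, $b_i=g_\nu(b_{i-1})$. This proves item 3. ∎

## 4. Proof of Proposition 2

We follow the strategy of [BC]: gather the jumps in disjoint towers, then apply Hayashi's shortcut argument. The point is that the constants must not depend on $\rho$.

### 4.1. Towers with a uniform margin

The following lemma is a quantitative substitute for the topological towers of [BC, §3].

**Lemma 5.** *Given $d,\Lambda,N$, there are $Q_1\ge1$ and $c>0$ with the following property. Let $g$ be a $\Lambda$-bi-Lipschitz homeomorphism of $\mathbb R^d$, and let $r>0$. Let $Z$ be a finite set such that, for each $z\in Z$, the points $g^kz$, $0\le k<Q_1$, are pairwise at distance at least $r$. Then there are open sets $V_\alpha$ of diameter less than $r$ such that:*

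* *the sets $g^k(V_\alpha)$, for all $\alpha$ and $0\le k\le N$, are pairwise disjoint;*
* *for each $z\in Z$, there are $0\le t<Q_1$ and $\alpha$ with $B(g^tz,cr)\subset V_\alpha$.*

*Proof.* We use the local lemma [EL]. Suppose each of finitely many events has probability at most $P$, and is independent of a family containing all but at most $\Delta$ of the others, where $\Delta\ge1$. If $4P\Delta\le1$, then with positive probability none of the events occurs.

Put $r_0=\sqrt d+2$ and rescale so that $r=3r_0$. Take independent random variables $X_\alpha$, $\alpha\in\mathbb Z^d$, uniform on $[0,1]$. The *score* of a pair $(\alpha,k)$ at a point $z$ is $X_\alpha-|g^kz-\alpha|$. The *competitors* of $(\alpha,k)$ are the other pairs $(\alpha',k')$ with $|k'-k|\le N$.

Let $V_\alpha$ be the set of points at which $(\alpha,0)$ scores strictly more than all its competitors. This set is open and lies in $B(\alpha,1+\sqrt d/2)$, so its diameter is less than $r$. A point lies in $g^k(V_\alpha)$ exactly when $(\alpha,-k)$ beats all its competitors at that point. This gives the required disjointness.

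Let $l$ be a large integer. Put $\delta=1/l!$ and $Q_1=(d+1)(2lN+1)$. Split $[0,Q_1)$ into $d+1$ windows of $2lN+1$ times each. Below, $C$ depends only on $d,\Lambda,N$.

Fix $z\in Z$. Call $(\alpha,k)$ *relevant* if $0\le k<Q_1$ and $|g^kz-\alpha|\le r_0$. There are at most $C$ relevant pairs at each time. Distinct relevant pairs have distinct $\alpha$. So their scores are independent, with densities at most $1$ supported in $[-r_0,1]$. At these times, an irrelevant pair scores less than $-1-\sqrt d$, while the best pair scores at least $-\sqrt d/2$.

Call a window *successful* if it contains a relevant pair, together with all the times of its competitors, such that this pair beats every competitor by at least $\delta$.

Start from a relevant pair at the middle of a window, and repeatedly move to a relevant competitor with a higher score. If the window is not successful, then either $l$ moves are possible, or two relevant scores in the window differ by less than $\delta$. There are at most $C^l$ possible paths of $l$ moves. Each has increasing scores with probability at most $(r_0+1)^{l+1}/(l+1)!$. The second event has probability at most $Cl^2\delta$. So a window fails with probability at most $C^l\delta$. By independence, all $d+1$ windows fail with probability at most $C^l\delta^{d+1}$.

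Put $\varrho=\delta\Lambda^{-Q_1}/4$, and let $Z'$ be a maximal $\varrho$-separated subset of $Z$. The failure events of $z,z'\in Z'$ involve a common variable only if $|z'-g^kz|\le2r_0\Lambda^{Q_1}$ for some $|k|<Q_1$. For a given $z$, this allows at most $C^l\delta^{-d}$ points $z'$. Since $C^l\delta\to0$, the local lemma applies when $l$ is large. Fix such an $l$, and fix values of the $X_\alpha$ for which every $z\in Z'$ has a successful window.

Moving $z$ by less than $2\varrho$ changes each score at times in $[0,Q_1)$ by less than $\delta/2$. Thus for each $z\in Z'$ there are $t$ and $\alpha$ with $g^t(B(z,2\varrho))\subset V_\alpha$. Every point of $Z$ is within $\varrho$ of $Z'$, so $c=\Lambda^{-Q_1}\varrho/(3r_0)$ works. ∎

### 4.2. A linear lemma

This is a form of Pugh's algebraic lemma [P]. The choice of weights is a matrix analogue of Forster's isotropic position [F].

**Lemma 6.** *Let $T_0,\dots,T_{N-1}\in GL_d(\mathbb R)$ satisfy $\|T_k^{\pm1}\|\le\Lambda^N$. There are a norm $\|\cdot\|$ with $|e|\le\|e\|\le\Lambda^{2N}|e|$, and norms $\|e\|_k=c_k|T_ke|$ with $\|e\|_k\ge\|e\|$, such that every vector $e$ can be written as $e_0+\dots+e_{N-1}$ with*
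$$\|e_k\|_k\le\frac dN\|e\|,\qquad\|e_0+\dots+e_k\|\le\|e\|\qquad(0\le k<N).$$

*Proof.* Put $Z_k=(T_k^{\mathsf T}T_k)^{-1}$. Minimize the determinant of $\Sigma=\sum_k t_kZ_k$ over positive weights with $\prod_k t_k=1$. A minimum exists because $\det\Sigma\ge t_k^d\det Z_k$ for every $k$.

At the minimum, the numbers $t_k\operatorname{tr}(\Sigma^{-1}Z_k)$ are all equal. Their sum is $d$, so each equals $d/N$. Hence $t_kZ_k\le(d/N)\Sigma$ as quadratic forms. Define
$$\|e\|^2=\langle e,\Sigma^{-1}e\rangle,\qquad\|e\|_k^2=\frac dN\langle e,(t_kZ_k)^{-1}e\rangle,\qquad e_k=t_kZ_k\Sigma^{-1}e.$$
The matrix inequality gives $\|e\|\le\|e\|_k$ and $\|e_k\|_k\le(d/N)\|e\|$.

The operators $t_kZ_k\Sigma^{-1}$ are positive and self-adjoint for $\|\cdot\|$, and their sum is $I$. So their partial sums have norm at most $1$.

Finally, the ratio of the extreme eigenvalues is at most $\Lambda^{4N}$ for each $Z_k$, and hence for $\Sigma$. Multiplying all the norms by a common factor gives the comparison with $|\cdot|$. ∎

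### 4.3. Gathering the jumps

Put $H=100/\eta$ and $m_0=61^d$. Fix an integer
$$N\ge4d(2H+2)^{2m_0}.$$
Take $Q_1$ and $c$ from Lemma 5, and put $Q_0=3Q_1$ and $r=\Lambda^{-Q_0}\rho/2$. Below, $C$ depends only on $f$ and $\eta$, and $\theta$ is small in terms of $f$ and $\eta$. In particular, $g$ is $\Lambda$-bi-Lipschitz.

If there is a jump at some $i>n-Q_0$, replace $z_{n-k}$ by $g^{-k}(z_n)$ for $0\le k\le Q_0$. This moves points by at most $C\theta\rho$. The new point $z_{n-Q_0}$ is within $C\theta\rho$ of a backward iterate, of order at most $Q_0$, of the old point $z_i$. We may therefore assume that every jump $i$ has these properties:

* its size is at most $C\theta\rho$, and $i\le n-Q_0$;
* the points $g^k(z_i)$, $0\le k\le Q_0$, are pairwise at distance at least $r$.

Apply Lemma 5 to the points $z_i$, $g^{Q_1}(z_i)$ and $g^{2Q_1}(z_i)$, for all jumps $i$. Call $\bigcup_{k=0}^Ng^k(V_\alpha)$ a *tower* with *base* $V_\alpha$. Discard the at most two towers that contain $z_0$ or $z_n$.

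For a given jump, the three visits provided by Lemma 5 are to distinct bases, since bases have diameter less than $r$. At least one of these bases is retained. Call a time $t$ *marked* if $B(z_t,cr/2)$ lies in a retained base. For small $\theta$, every jump $i$ is then followed by a marked time in $[i,i+Q_0)$.

Define $y_0=z_0$ and
$$y_{t+1}=\begin{cases}g(z_t)&\text{if }t\text{ is marked},\\ g(y_t)&\text{otherwise.}\end{cases}$$
Let $t'$ be the last marked time before $t$, or $0$ if there is none. Then $y_t=g^{t-t'}(z_{t'})$, and every jump $i\in(t',t]$ of the sequence $(z_i)$ satisfies $i>t-Q_0$. Hence $|y_t-z_t|\le C\theta\rho$ for all $t$, and $y_n=z_n$. In particular, at a marked time $y_t$ and $z_t$ lie in the same base.

It follows that $(y_t)$ meets the retained towers only in complete *passages*
$$a,\ g(b),\ \dots,\ g^N(b),$$
where $a$ and $b$ lie in one base $V$. Either $a=b$, or else $|a-b|\le C\theta\rho$ and $B(a,cr/4)\subset V$. There are no jumps outside these passages.

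### 4.4. Shortcuts

The two rounds of shortcuts below follow [H, A, BC]; see also [AC, §3.2].

We treat the finitely many visited retained towers one at a time. A shortcut joins the beginning of a passage to the end of a later passage in the same tower, and deletes everything in between. In the other towers this only deletes whole passages, which preserves all the properties obtained below.

Fix a base $V$ and a point $o\in V$. Apply Lemma 6 to $T_k=Dg^k(o)$. For small $\theta$, uniform continuity of $Df$ gives
$$\tfrac12|T_k(z-z')|\le|g^kz-g^kz'|\le2|T_k(z-z')|\qquad(z,z'\in V,\ 0\le k<N).\tag{11}$$
Let $\ell(a)$ be the $\|\cdot\|$-distance from $a$ to the complement of $V$. For small $\theta$, every passage $(a,b)$ satisfies $\|a-b\|\le\ell(a)/10$.

**First round.** Go through the passages in chronological order. Given the current passage $(a,b)$, let $(a',b')$ be the last passage, possibly the current one, with $\|a'-a\|\le\ell(a)/10$. Shortcut to $(a,b')$, and continue with the next passage.

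Afterwards, every passage satisfies $\|a-b\|\le\ell(a)/4$. The entry points $a,a'$ of distinct passages satisfy
$$\|a-a'\|>\tfrac1{10}\min(\ell(a),\ell(a')).\tag{12}$$
Lemma 6 assigns to each passage a path $\gamma^a_0=a,\dots,\gamma^a_N=b$ with
$$\|\gamma^a_k-a\|\le\ell(a)/4,\qquad\|\gamma^a_{k+1}-\gamma^a_k\|_k\le\frac dN\ell(a).$$

**Second round.** The *$k$-ball* of a path $\gamma$ is the closed $\|\cdot\|_k$-ball with centre $\gamma_k$ and radius $H\|\gamma_{k+1}-\gamma_k\|_k$. It may be a single point.

Treat the levels $k=0,\dots,N-1$ in order. As long as the $k$-balls of a path $\gamma$ and a later path $\gamma'$ meet, shortcut to
$$(\gamma_0,\dots,\gamma_k,\gamma'_{k+1},\dots,\gamma'_N).$$
This terminates with pairwise disjoint $k$-balls, and creates no new balls at other levels. We must check that the $k$-balls stay in $V$.

When level $k$ begins, each path agrees from index $k$ onwards with some $\gamma^a$, and distinct paths have distinct $a$. Give this path the label $I=\{a\}$. At each shortcut, give the new path the union of the two labels. For a label $I$, put $\ell_I=\max_{a\in I}\ell(a)$. Let $\Delta_I$ be the $\|\cdot\|_k$-diameter of the set $\{\gamma_k^a,\gamma^a_{k+1}:a\in I\}$. This set contains the points of index $k$ and $k+1$ of the path labelled $I$.

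At a shortcut, $\Delta_{I\cup I'}\le(H+1)(\Delta_I+\Delta_{I'})$. By induction,
$$\Delta_I\le(2H+2)^{|I|-1}\frac dN\ell_I.$$
By the choice of $N$,
$$|I|\le2m_0\quad\Longrightarrow\quad(H+1)\Delta_I\le\ell_I/8.\tag{13}$$

Suppose that $|I|\le2m_0$, and choose $a_*\in I$ with $\ell(a_*)=\ell_I$. Every $a\in I$ satisfies
$$\|a-a_*\|\le\ell_I/4+\Delta_I+\ell_I/4\le3\ell_I/4,$$
and so $\ell(a)\ge\ell_I/4$. By (12), the points of $I$ are $\ell_I/40$-separated. Comparing volumes gives $|I|\le61^d=m_0$.

Thus merging two labels of size at most $m_0$ always gives a label of size at most $m_0$. So the bound in (13) holds for every label. The $k$-ball of the path labelled $I$ therefore lies within $\|\cdot\|$-distance $\ell_I/4+(H+1)\Delta_I<\ell(a_*)$ of $a_*$. Hence it lies in $V$.

**The perturbation.** Consider a final path $\gamma$ and a level $k<N$. By (11), the image of its $k$-ball under $g^k$ contains the Euclidean ball with centre $g^k\gamma_k$ and radius $(H/4)|g^k\gamma_{k+1}-g^k\gamma_k|$.

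If this radius is positive, use a bump function supported in this ball to move $g^k\gamma_k$ to $g^k\gamma_{k+1}$, with derivative within $8/H$ of the identity. All these balls, including those of radius zero, are pairwise disjoint and lie in the corresponding tower levels. So the bumps define a diffeomorphism $h$ with
$$\|h-\mathrm{id}\|_{C^1}\le8/H+\Lambda^Nr\le\eta.$$

The map $g\circ h$ sends $g^k\gamma_k$ to $g^{k+1}\gamma_{k+1}$. It equals $g$ at the top level of each tower and outside the retained towers. The shortened sequence, with each passage replaced by $(g^k\gamma_k)_{0\le k\le N}$, is therefore an orbit segment of $g\circ h$.

Its first and last terms were never deleted, so it has positive length and joins $z_0$ to $z_n$. All its points lie within $C\rho\le\eta$ of the original sequence. ∎

This completes the proof of Theorem A.

## 5. Proofs of the corollaries

**Corollary B.** We may assume that $\mathcal V$ is open. Let $\mathcal C$ be the set of triples $(f,x,y)\in\mathcal K\times M^2$ such that $x\dashv y$ for $f$. Any limit of triples admitting $\varepsilon_k$-pseudo-orbits, with $\varepsilon_k\to0$, belongs to $\mathcal C$. So $\mathcal C$ is compact. Moreover, each neighbourhood of $\mathcal C$ contains all triples admitting an $\varepsilon$-pseudo-orbit, for some $\varepsilon>0$.

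Fix $(f,x,y)\in\mathcal C$. Take $h\in\mathcal V$ from Theorem A, and let $n\ge1$ be minimal with $(hf)^n(x)=y$. Choose a closed coordinate ball around $y$ that avoids $(hf)^i(x)$ for $1\le i<n$. Let $(k_t)$ be a smooth family of diffeomorphisms supported in this ball, with $k_0=\mathrm{id}$, such that $k_t$ is translation by $t$ near $y$. Restrict $t$ to a closed ball small enough that $k_th\in\mathcal V$.

For every $(f',x',y')$ close to $(f,x,y)$, we have $(k_thf')^n(x')=k_t\big((hf')^n(x')\big)$. This equals $y'$ for a suitable $t$. Cover $\mathcal C$ by finitely many such neighbourhoods. Let $\mathcal H$ be the union of the corresponding families $\{k_th\}$, and let $n_0$ be the largest $n$. ∎

**Corollary C.** Let $\mathcal K_j$ be the set of diffeomorphisms with $\|f\|_{C^{1+1/j}}\le j$ and $\|Df^{-1}\|\le j$. It is compact in $\mathrm{Diff}^1(M)$. Every $C^{1+\alpha}$ diffeomorphism belongs to $\mathcal K_j$ for all large $j$.

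Apply Corollary B to $\mathcal K_j$ and $\mathcal V_j=\{h:\|h-\mathrm{id}\|_{C^1}<4^{-j}\}$. Let $B_j$ bound $\|h-\mathrm{id}\|_{C^2}$ on the resulting set $\mathcal H_j$. Put
$$\omega(t)=\sum_{j\ge2}\Big(2^j\min(4^{-j},B_jt)+2^{-j}t^{1/j}\Big).$$
This is a concave modulus of continuity, and every $C^{1+\alpha}$ map is $C^{1,\omega}$.

For $h\in\mathcal H_j$, the oscillation of $D(h-\mathrm{id})$ at distance $t$ is at most $C\min(4^{-j},B_jt)\le C2^{-j}\omega(t)$. By the chain rule and the concavity of $\omega$, we get $\|h\circ f-f\|_{C^{1,\omega}}\le C_f2^{-j}$. Let $j\to\infty$. ∎

**Corollary D.** Items 1 and 3 are special cases of Theorem A. For item 2, recall that $\Omega(g)\subset\mathcal R(g)$ and that $\mathcal R$ is upper semicontinuous in the $C^0$ topology. So $\Omega(f)=\mathcal R(f)$ excludes $C^0$ explosions, and hence $C^1$ explosions. Conversely, if $x\in\mathcal R(f)\setminus\Omega(f)$, then item 1 produces a $C^1$ explosion. ∎
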